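\documentclass[10pt]{article}
\usepackage[british]{babel}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dd}{\mathrm d}
\newcommand{\bk}{\mathbf k}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\gl}{\underline g}
\newcommand{\gu}{\overline g}

\begin{document}

\title{Superdiffusive limit of the viscous and hyperviscous stochastic\\ Navier--Stokes equations with white noise invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

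\begin{abstract}
We prove an invariance principle at fixed coupling for the 2d stochastic Navier--Stokes equation with white noise invariant measure and dissipation $(-\Delta)^\theta$, for every $\theta\ge1$, on the torus and in infinite volume. The effective viscosity grows like $\sqrt{\log t/(16\pi)}$, and the scaling limit is a linear Stokes equation which depends neither on $\theta$ nor on the bare viscosity. In particular, the condition $\theta>1$ in the theorem of Gubinelli and Turra is sharp at its endpoint.
\end{abstract}

\section{Introduction}

We study the two dimensional stochastic Navier--Stokes equation
\begin{equation}\label{eq:ns}
\partial_tu=-\nu A^\theta u-u\cdot\nabla u-\nabla p-\sqrt{2\nu}\,\nabla^\perp A^{(\theta-1)/2}\xi,\qquad \operatorname{div}u=0,
\end{equation}
where $A=-\Delta$, $\nu>0$, $\theta\ge1$ and $\xi$ is a space-time white noise. A coupling constant in front of $u\cdot\nabla u$ can be absorbed into $\nu$ by a time change. The divergence-free white noise is formally invariant.

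For $\theta>1$, Gubinelli and Jara~\cite{GJ} constructed stationary solutions as limit points of Galerkin approximations. Gubinelli and Turra~\cite{GT} showed that the approximations converge, and that the limit is the unique solution of a martingale problem. They left open the behaviour of the approximations in the physical case $\theta=1$.

We settle this question. For $\theta=1$ the approximations with cutoff $m$ have no continuous limit. Once time is slowed down by the factor $\sqrt{\log m}$, they converge to the solution of
\begin{equation}\label{eq:stokes}
\partial_tZ=-\nu_*AZ-\sqrt{2\nu_*}\,\nabla^\perp\xi,\qquad \nu_*=\frac1{\sqrt{8\pi}} .
\end{equation}
The same process describes the hyperviscous equation at large scales. For every $\theta>1$ and $\nu>0$, the stationary solution of~\eqref{eq:ns}, which involves no cutoff, satisfies
\begin{equation}\label{eq:large}
m\,u\Big(\frac{m^2t}{\sqrt{\log m}},\,mx\Big)\longrightarrow Z(t,x)\qquad\text{in law, as }m\to\infty .
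\end{equation}
Both statements follow from Theorem~\ref{thm:main}. Theorem~\ref{thm:visc} gives the sharp growth of the viscosity in real time.

The $\sqrt{\log t}$ law was predicted by Wainwright, Alder and Gass~\cite{WAG} and by Forster, Nelson and Stephen~\cite{FNS}. To our knowledge, the existing results for $\theta=1$ are all in the \emph{weak coupling} regime, where the nonlinearity is multiplied by $\hat\lambda/\sqrt{\log m}$. There Cannizzaro and Kiedrowski~\cite{CK} proved tightness and non-triviality. Kotitsas, Romito, Yang and Zhu~\cite{KRYZ}, following~\cite{CGT}, identified the limit as a Stokes equation with viscosity $(1+\hat\lambda^2/8\pi)^{1/2}$. For $\theta<1$ the nonlinearity of the regularised equation disappears at large scales~\cite{CK}, so $\theta\ge1$ is the whole range in which~\eqref{eq:large} can hold. We do not treat the removal of the cutoff at fixed coupling for $\theta<1$.

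At fixed coupling, the closest work is the superdiffusive central limit theorem of Cannizzaro, Moulard and Toninelli~\cite{CMT} for the 2d stochastic Burgers equation. It was extended to other nonlinearities in~\cite{CKM}, and to the exclusion process, with convergence in path space, by Moulard~\cite{Mou}. These models belong to the $(\log t)^{2/3}$ class, and their bare diffusion survives in the direction transverse to the drift. Here all of the bare dissipation vanishes in the limit. In the $\sqrt{\log t}$ class, bounds with diverging corrections are known for the anisotropic KPZ equation~\cite{CET}. A central limit theorem is known, by different methods, for a particle in a frozen random drift~\cite{ABK}.

We work in the Fock space setting of~\cite{GP,GT}, with correctors defined as in~\cite{LY,CGT}. The usual recursion over chaoses relates the viscosity $h_n$ felt by the $n$-th chaos to $\int 1/h_{n+1}$. When the bare viscosity is negligible, this determines $h_nh_{n+1}$ but not $h_n/h_{n+1}$. The ratio is decided at microscopic scales, where there is no small parameter. We therefore make no attempt to approximate the corrector. We prove that the \emph{exact} corrector of a single Fourier mode is small in $L^2$, and use it to build correctors on the higher chaoses, as in the two-scale expansions of homogenisation. This yields a closed mode-coupling equation with a controlled error, which we solve asymptotically.

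\paragraph{Plan of the paper.}
Section~\ref{s:gal} describes the Galerkin approximations and their generator. In Section~\ref{s:limit} we state the main results and derive them from Proposition~\ref{prop:key} on correctors. That proposition is the heart of the matter and is proved in Section~\ref{s:res}. The bounds on the drift are proved in Section~\ref{s:drift}, and the two additional estimates needed for $\theta>1$ in Section~\ref{s:hyper}. Appendix~\ref{s:app} deals with domains.

\paragraph{Notation.}
Throughout, $m$ is large and
\[
\ell=\log m,\qquad\lambda=\sqrt\ell,\qquad c_0=\frac1{16\pi},\qquad \jb k=(1+|k|^2)^{1/2},\qquad \ell_k=1+\log_+\frac m{\jb k}.
\]
Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $\theta$, $\nu$ and fixed auxiliary exponents. They never depend on the parameters $m,M,R$ introduced below. Likewise $o(1)$ refers to $m\to\infty$, uniformly in $M$ and $R$.

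\section{Galerkin approximations}\label{s:gal}

Consider the torus of side $R\ge1$ and the modes $\Lambda=\{k\in\frac{2\pi}R\mathbb Z^2:0<|k|\le M\}$. Let $P_M$ be the orthogonal projection onto the span of the fields $e_k=iR^{-1}|k|^{-1}k^\perp e^{ik\cdot x}$, $k\in\Lambda$. Rescaling~\eqref{eq:ns} by $u\mapsto m\,u(m^2t,mx)$ and projecting gives
\begin{equation}\label{eq:gal}
\dd u=-\big(s(\mathrm D)u+P_M(u\cdot\nabla u)\big)\dd t+\sqrt{2s(\mathrm D)}\,P_M\,\dd B,\qquad s(k)=\nu m^{2-2\theta}|k|^{2\theta},
\end{equation}
where $B$ is a cylindrical Wiener process. We always assume that the parameters are \emph{admissible}, meaning that
\[
\theta=1\ \text{ and }\ M=m,\qquad\text{or}\qquad\theta>1\ \text{ and }\ M\ge Rm^2 .
\]
The finite dimensional equation~\eqref{eq:gal} is globally well posed and preserves the standard Gaussian measure $\mu$, see~\cite[Section~7]{GJ}. In~\cite{GT} the modes above the cutoff are kept as independent Ornstein--Uhlenbeck processes, which affects none of our limits. Unless stated otherwise, $u$ is stationary. We write $T_t$ for its semigroup and $\cL$ for its generator.

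The variables $X_k=\int u\cdot e_k$ form an orthonormal basis of the first chaos of the complex space $\cH=L^2(\mu)=\bigoplus_n\cH_n$. We identify $\cH_n$ isometrically with the symmetric functions in $\ell^2(\Lambda^n)$, and call $\bk=(k_1,\dots,k_n)$ a configuration of momenta. Let $\diamond$ be the Wick product, $a_k^*=X_k\diamond{}$ and $a_k=\partial/\partial X_k$. The operator $\dG(f)=\sum_kf(k)a_k^*a_k$ multiplies by $\sum_if(k_i)$. We set
\[
\cN=\dG(1),\quad S=\dG(s),\quad S_\lambda=\lambda+S,\quad E=\dG(|k|^2),
\]
\[
\cE=1+\dG\big(|k|^2\vee m^{2-2\theta}|k|^{2\theta}\big),\qquad \tau=\log_+\big(m\,\cE^{-1/2}\big).
\]
The projection onto $\bigoplus_{n\ge2}\cH_n$ is denoted by $\Pi$. All computations take place in $\cC=\bigcap_j\operatorname{dom}\cN^j$, see Lemma~\ref{lem:dom}.

By It\^o's formula, $\cL=-S+\cG$ with $\cG=R^{-1}\sum_{p,q}c(p,q)X_pX_qa_{p+q}$. Here $p$, $q$ and $k=p+q$ range over $\Lambda$, and
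\[
c(p,q)=\frac{(q^\perp\cdot k)(p\cdot k)+(p^\perp\cdot k)(q\cdot k)}{2|k||p||q|}.
\]
If $\phi$ is the angle between $p$ and $k$, then
\begin{equation}\label{eq:c}
|c(p,q)|\le|k|,\qquad c(p,q)^2=|k|^2\big(\sin^2\phi\cos^2\phi+O(|k|/|p|)\big).
\end{equation}
The truncated Euler flow preserves $\mu$, so $\cG$ is antisymmetric. Since multiplication by $X_k$ equals $a_k^*+a_{-k}$, it follows as in~\cite{GT} that
\[
\cG=\cG_++\cG_-,\qquad \cG_+=R^{-1}\sum_{p,q}c(p,q)a_p^*a_q^*a_{p+q},\qquad\cG_-=-\cG_+^* .
\]
These operators have real kernels and preserve the total momentum $\sum_ik_i$. We put $J_k=\cG_+X_k$. Its kernel is $\sqrt2R^{-1}c(p,q)1_{p+q=k}$, and $\cG_+=\sum_kJ_k\diamond a_k$. The operators $S$ and $\cG_+$ are derivations of the Wick product, whereas
\begin{equation}\label{eq:leib}
\begin{gathered}
\cG_-(\varphi\diamond\psi)=\cG_-\varphi\diamond\psi+\varphi\diamond\cG_-\psi+\mathcal B(\varphi,\psi),\\
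\mathcal B(\varphi,\psi)=-2R^{-1}\sum_{p,q}c(p,q)\,a^*_{p+q}(a_p\varphi\diamond a_q\psi).
\end{gathered}
\end{equation}

The operator $\cG_+$ splits one momentum $k_i$ of a configuration $\bk$ into $p$ and $q=k_i-p$. We call the new configuration $\bk'$. If $b$ is a real function of such a splitting, symmetric in $p,q$ and in the remaining momenta, we define for $\varphi\in\cH_n$
\[
\cG_+[b]\varphi=n\sqrt{n+1}\,R^{-1}\operatorname{Sym}\big[b\,c(p,q)\,\varphi(p+q,k_2,\dots,k_n)\big].
\]
Thus $\cG_+[1]=\cG_+$. We write $\int_p$ for $R^{-2}\sum_p$. It approximates $(2\pi)^{-2}\int\dd p$ and gives mass $O(r^2)$ to every disc of radius $r\ge1$.

\begin{lemma}\label{lem:drift}
Let $\varphi\in\cH_n$, $n\ge1$.

\emph{(i)} Let $\Gamma\ge0$ be a multiplier. Let $\varpi(p,q;\bk')>0$ satisfy $\sum_{i\ne j}\varpi(k_i',k_j';\bk')\le1$ for all $\bk'$ reached by a splitting with $b\neq0$. Then
\begin{equation}\label{eq:schur}
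\|\Gamma^{1/2}\cG_+[b]\varphi\|^2\le\sum_{\bk}|\varphi(\bk)|^2\sum_i|k_i|^2\int_p\frac{\Gamma(\bk')\,b^2}{\varpi(p,q;\bk')} .
\end{equation}

\emph{(ii)} Let $g:\mathbb R_+\to(0,\infty)$ be non-increasing and $G(t)=c_0\int_0^tg$. Uniformly in $g$ and $n$,
\[
\Big|\,\|(g(\tau)/\cE)^{1/2}\cG_+\varphi\|-\|(G(\tau)E)^{1/2}\varphi\|\,\Big|\lesssim\big(g(0)\,n\log(en)\big)^{1/2}\|E^{1/2}\varphi\| .
\]
The resulting upper bound also holds for $\cG_+[b]$ when $|b|\le1$.
\end{lemma}

The proof is given in Section~\ref{s:drift}. The next lemma is trivial for $\theta=1$. For $\theta>1$ it says that the drift creates an ordinary viscosity out of the hyperviscosity, and it is proved in Section~\ref{s:hyper}. It will be essential that $\gamma<1/2$.

\begin{lemma}\label{lem:hypo}
Let $\gamma=(1-\theta^{-2})/2$. For all centred $w\in\cC$,
\[
\|\cN^{-\gamma/2}\cE^{1/2}w\|\lesssim\|S_\lambda^{1/2}w\|+\|(m^2+S+\cN^{-\gamma}\cE)^{-1/2}\Pi\cG w\| .
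\]
\end{lemma}

We also need a rough bound on increments. Let $\mathsf M^\psi_t=\psi(u_t)-\psi(u_0)-\int_0^t\cL\psi(u_r)\dd r$. The It\^o trick and hypercontractivity (\cite{GJ}, \cite[Section~2]{GT}) give, for $p\geq 2$ and centred polynomials $\psi$ of degree at most four,
\begin{equation}\label{eq:ito}
\Big\|\int_0^t\psi(u_r)\dd r\Big\|_{L^p}\lesssim_pt^{1/2}\|S^{-1/2}\psi\|,\qquad\|\mathsf M_t^\psi\|_{L^p}\lesssim_pt^{1/2}\|S^{1/2}\psi\| .
\end{equation}

\begin{lemma}\label{lem:incr}
For $\varphi\in\cH_1$ and $p\ge2$ we have $\|\varphi(u_t)-\varphi(u_0)\|_{L^p}\lesssim_p(\ell t)^{1/2}\|\cE^{1/2}\varphi\|$.
\end{lemma}

\begin{proof}
Write $\cG\varphi=J'+J''$, where $J'$ is the part in which both momenta have modulus at most $m$. By~\eqref{eq:c},
\begin{equation}\label{eq:Jprime}
\|E^{-1/2}J'\|+\|S^{-1/2}J''\|+\|S^{1/2}\varphi\|\lesssim\ell^{1/2}\|\cE^{1/2}\varphi\| .
\end{equation}
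For $\theta=1$ we have $S=\nu E$, and~\eqref{eq:ito} concludes the proof. For $\theta>1$ only $\int_0^tJ'(u_r)\dd r$ remains to be bounded. This is done at the end of Section~\ref{s:hyper}.
\end{proof}

\section{The scaling limit}\label{s:limit}

Set $U_t=u_{t/\lambda}$. When $R\to\infty$ we regard $U_t$ as a periodic distribution on $\mathbb R^2$.

\begin{theorem}\label{thm:main}
Fix $\theta\ge1$ and $\nu>0$. Take a sequence of admissible parameters with $m\to\infty$, and with $R$ either constant or tending to infinity. Then $U$ converges in law in $C(\mathbb R_+;\mathcal S')$ to the stationary solution $Z$ of~\eqref{eq:stokes} with white noise marginals, on the torus or on $\mathbb R^2$ respectively.

If $R$ is constant, the convergence also holds for $U_0=P_MZ_0$, where the law of $Z_0$ is any probability measure absolutely continuous with respect to white noise.
\end{theorem}

\begin{theorem}\label{thm:visc}
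For fixed $t,K>0$, uniformly in $k\in\Lambda$ with $|k|\le K$,
\[
\mathbb E|X_k(U_t)-X_k(U_0)|^2=(2+o(1))\big(1-e^{-\nu_*|k|^2t}\big).
\]
\end{theorem}

The error in Theorem~\ref{thm:visc} is relative and uniform in $R$, so one may divide by $|k|^2$ and send $k\to0$. In the units of~\eqref{eq:ns}, the Green--Kubo viscosity at time $T=m^2/\lambda$ is therefore asymptotic to $\nu_*\lambda\sim\sqrt{\log T/(16\pi)}$.

Both theorems rest on the following result, proved in Section~\ref{s:res}. Let $\cH_{n,K}\subset\cH_n$ consist of the functions supported on momenta of modulus at most $K$.

\begin{proposition}\label{prop:key}
For $k\in\Lambda$ there are $w_k\in\Pi\cC$, of total momentum $k$, and $d(k)>0$ such that
\begin{equation}\label{eq:corr}
\cL(X_k+w_k)=-d(k)X_k+\lambda w_k,\qquad d(k)=s(k)+\|S_\lambda^{1/2}w_k\|^2 .
\end{equation}
Uniformly in $|k|\le\ell$, and for every $\delta>0$,
\begin{equation}\label{eq:key}
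\|w_k\|\lesssim_\delta\ell^{-1/3+\delta}(1\wedge|k|),\qquad d(k)=(\nu_*+o(1))\lambda|k|^2 .
\end{equation}
Moreover, for fixed $n$ and $K$, uniformly in $\varphi\in\cH_{n,K}$,
\begin{equation}\label{eq:resconv}
\|\lambda(\lambda-\cL)^{-1}(1+\nu_*E)\varphi-\varphi\|\le o(1)\|\varphi\| .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1.} We first prove convergence of the finite dimensional distributions, by the Trotter--Kato argument. For $\varphi\in\cH_{n,K}$ of norm one, let $\varphi_t=e^{-\nu_*tE}\varphi$ and $\Phi_t=\lambda(\lambda-\cL)^{-1}(1+\nu_*E)\varphi_t$. By~\eqref{eq:resconv}, both $\Phi_t-\varphi_t$ and its time derivative are $o(1)$ in $\cH$. Since $\lambda^{-1}\cL\Phi_t=\Phi_t-(1+\nu_*E)\varphi_t$, we get $(\partial_t-\lambda^{-1}\cL)\Phi_t=o(1)$. Duhamel's formula gives
\begin{equation}\label{eq:semi}
\|T_{t/\lambda}\varphi-e^{-\nu_*tE}\varphi\|\le(1+t)\,o(1).
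\end{equation}
This extends to $\varphi=e^{iu(f)}$ for a fixed test function $f$. Indeed, $\|\cN^{1/2}\varphi\|$ and $\|E^{1/2}\varphi\|$ are bounded, so $\varphi$ is uniformly approximated in $\bigoplus_{j\le n}\cH_{j,K}$.

Now $e^{-\nu_*tE}$ is the semigroup of $P_MZ$, and it maps $e^{iu(f)}$ to a multiple of $\exp(iu(e^{-\nu_*tA}f))$. By the Markov property and induction, the joint characteristic functions of $U$ and of $P_MZ$, conditional on the initial value, differ by $o(1)$ in $L^2(\mu)$. The covariance of $P_MZ$ converges to that of $Z$, as a Riemann sum if $R\to\infty$. This proves the claim in the stationary case. As characteristic functions are bounded, it also covers initial laws with an $L^1$ density.

\textbf{Step 2.} It suffices to prove tightness in the stationary case, since tightness is inherited under a fixed $L^1$ density. By Mitoma's criterion~\cite{Mit} we may consider $\varphi(U_t)$ for $\varphi=u(f)$ and $t\le T$. Lemma~\ref{lem:incr} and Kolmogorov's criterion give, for $p>2$,
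\begin{equation}\label{eq:osc}
\Big\|\sup_{t\le h}|\varphi(U_t)-\varphi(U_0)|\Big\|_{L^p}\lesssim_p(\lambda h)^{1/2}\|\cE^{1/2}\varphi\| .
\end{equation}
Since $f$ is smooth, this shows that the modes $|k|>\ell$ are negligible. So assume $\varphi=\sum_{|k|\le\ell}f_kX_k$ and put $w=\sum f_kw_k$. By orthogonality, $\|w\|\lesssim\ell^{-1/3+\delta}$. By~\eqref{eq:corr}, the process $(\varphi+w)(U_t)$ has the continuous version
\[
Y_t=Y_0+\int_0^t\big(w-\lambda^{-1}\dG(d)\varphi\big)(U_r)\,\dd r+\mathsf M_t,\qquad \mathsf M_t=\mathsf M^{\varphi+w}_{t/\lambda}.
\]
The integral is tight, because its integrand is bounded in $L^2$ by~\eqref{eq:key}.

For the martingale, fix $h\le1$. Up to $o(1)$ in $L^2$, the variable $\mathsf M_h$ is the sum of $\varphi(U_h)-\varphi(U_0)$ and a term of size $O(h)$ in $L^4$. The first has bounded moments and is asymptotically Gaussian with variance $O(h)$, by Step~1. Doob's inequality then gives, for $\varrho>0$,
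\[
\limsup_{m\to\infty}\mathbb P\Big(\sup_{t\le h}|\mathsf M_t|>2\varrho\Big)\le\varrho^{-1}\limsup_{m\to\infty}\mathbb E(|\mathsf M_h|-\varrho)_+\lesssim h^2\varrho^{-4}.
\]
As $\mathsf M$ has stationary increments, it is tight, and so is $Y$.

Finally, take a grid of mesh $h=\ell^{-3/5}$ in $[0,T]$. The maximum of $|w(U_t)|$ over the grid has second moment $O(\ell^{3/5-2/3+2\delta})=o(1)$. By~\eqref{eq:osc}, the largest oscillation of $\varphi(U)$ between neighbouring grid points has $p$-th moment $O(\ell^{3/5-p/20})$, which is $o(1)$ for $p>12$. Hence $\sup_{t\le T}|\varphi(U_t)-Y_t|\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:visc}]
For $|k|$ bounded away from zero the claim follows from~\eqref{eq:semi}. For small $k$, \eqref{eq:corr} and~\eqref{eq:key} show that $X_k(U_t)-X_k(U_0)$ differs from $\mathsf M_{t/\lambda}^{X_k+w_k}$ by $o(1)|k|+O(|k|^2)$ in $L^2$. The second moment of this martingale is $2t(d(k)/\lambda-\|w_k\|^2)=2t(\nu_*+o(1))|k|^2$.
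\end{proof}

\begin{corollary}
Let $\theta=1$ and $R=1$. As $m\to\infty$, the values of the stationary Galerkin approximation $u$ at distinct fixed times converge in law to independent white noises. In particular, no subsequence is tight in $C(\mathbb R_+;\mathcal S')$.
\end{corollary}

\begin{proof}
Let $\varphi=e^{iu(f)}-\mathbb Ee^{iu(f)}$ and $t,r>0$. By contractivity and~\eqref{eq:semi},
\[
\limsup\|T_t\varphi\|\le\limsup\|T_{r/\lambda}\varphi\|\le e^{-\nu_*r}.
\]
Let $r\to\infty$ and use the Markov property.
\end{proof}

\begin{corollary}
Let $\theta>1$. Let $u$ be the stationary solution of~\eqref{eq:ns} from~\cite{GT} on the torus of side $m$, or any limit point on $\mathbb R^2$ of these periodic solutions as the period tends to infinity. Then~\eqref{eq:large} holds in $C(\mathbb R_+;\mathcal S')$, on the unit torus or on $\mathbb R^2$ respectively.
\end{corollary}

\begin{proof}
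Limit points exist by Lemma~\ref{lem:incr}. For each $m$, the left-hand side of~\eqref{eq:large} is a limit in law of $U$ as $M\to\infty$, followed in the second case by $R\to\infty$. Given finitely many test functions, choose admissible $M,R$ (with $R\ge m$ in the second case) for which the tested processes are within Prokhorov distance $1/m$. Then apply Theorem~\ref{thm:main} and Mitoma's criterion.
\end{proof}

\section{The resolvent equation}\label{s:res}

Fix a small $\varepsilon>0$ and let $\alpha=\frac12-\varepsilon$. Implicit constants may now depend on $\varepsilon$. The constant $C$ in a factor $\ell^{C\varepsilon}$ does not.

\subsection{A priori estimates}

Let $\eta=1/(2\theta^2)$ and $z_n=(n+n_0)^{1+\eta}$, where $n_0$ will be chosen large depending on $\varepsilon$. Define
\[
\gl_n(t)=(n+n_0)^{-\gamma}\Big(1+\frac t{z_n}\Big)^\alpha,\qquad\gu_n(t)=\frac{z_n+t}{\gl_n(t)},\qquad\cD=\gl_\cN(\tau)\cE,\qquad\overline\cD=\gu_\cN(\tau)\cE .
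\]
The operator $\cD$ will serve as a lower bound for the effective dissipation. Note that
\begin{equation}\label{eq:Dlow}
\cN^{-2}(1+\tau)^\alpha\cE\lesssim\cD\le(1+\tau)^\alpha\cE .
\end{equation}

\begin{lemma}\label{lem:coer}
If $n_0$ is large enough, then for all centred $w\in\cC$
\begin{equation}\label{eq:coer}
\|\cD^{1/2}w\|\lesssim\|S_\lambda^{1/2}w\|+\|(S_\lambda+\cD)^{-1/2}\Pi\cG w\| .
\end{equation}
Moreover, for $\varphi\in\cH_n$ and $|b|\le1$,
\begin{equation}\label{eq:sector}
\|\cD^{-1/2}\cG_+[b]\varphi\|\lesssim\ell^\varepsilon n^{1-\eta/2}\|\cD^{1/2}\varphi\| .
\end{equation}
\end{lemma}

\begin{proof}
Direct integration gives
\[
\int_0^t\frac1{\gl_n}\le\frac{\gu_n(t)}{1-\alpha},\qquad\int_0^t\frac1{\gu_n}=\frac{\gl_n(t)-\gl_n(0)}\alpha,\qquad\gl_n(0)\gu_n(0)=z_n .
\]
As $n_0\to\infty$, the ratios $\gl_{n+1}/\gl_n$ and $\gu_{n+1}/\gu_n$ tend to $1$, and $n\log(en)/z_n$ tends to $0$, uniformly in $n$ and $t$. Apply Lemma~\ref{lem:drift}(ii) with $g=1/\gl_{n+1}$ and with $g=1/\gu_{n+1}$. Given $\delta>0$, we obtain for large $n_0$
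\begin{align}
\|\cD^{-1/2}\cG_+[b]w\|&\le\Big(\sqrt{\tfrac{c_0}{1-\alpha}}+\delta\Big)\|\overline\cD^{1/2}w\|,\label{eq:up}\\
\|\overline\cD^{-1/2}\cG_+w\|&\ge\Big(\sqrt{\tfrac{c_0}\alpha}-\delta\Big)\|\cD^{1/2}w\|-O(1)\|(\lambda+\cN^{-\gamma}\cE)^{1/2}w\| .\label{eq:low}
\end{align}
In~\eqref{eq:low} we used that $E=\cE-1$ where $\tau>0$, and that $\gl_n(\tau)\lesssim\lambda$. Since $\gu_n(\tau)/\gl_n(\tau)\lesssim n^{2-\eta}\ell^{2\varepsilon}$, \eqref{eq:up} implies~\eqref{eq:sector}.

Now write $\cG_+w=\Pi\cG w-\Pi\cG_-w$. The adjoint of~\eqref{eq:up} yields
\[
\|\overline\cD^{-1/2}\cG_+w\|\le\|\overline\cD^{-1/2}\Pi\cG w\|+\Big(\sqrt{\tfrac{c_0}{1-\alpha}}+\delta\Big)\|\cD^{1/2}w\| .
\]
Because $\alpha<1-\alpha$, for small $\delta$ we can combine this with~\eqref{eq:low} and absorb the last term. Hence
\[
\|\cD^{1/2}w\|\lesssim\|\overline\cD^{-1/2}\Pi\cG w\|+\|(\lambda+\cN^{-\gamma}\cE)^{1/2}w\| .
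\]
We have $S\lesssim\cE$, $\lambda\lesssim(1+\tau)^{1/2}\cE$ and $\tau\cE\le m^2$. So $S_\lambda+\cD$ is bounded by a constant multiple of $\overline\cD$, and also of $m^2+S+\cN^{-\gamma}\cE$. Lemma~\ref{lem:hypo} now gives~\eqref{eq:coer}.
\end{proof}

\begin{lemma}\label{lem:res}
Let $w\in\cC$ be centred. Suppose that $(\lambda-\cL)w=f$, or that $w=\Pi w$ and $\Pi(\lambda-\cL)w=f$. Then for every $j\ge0$
\[
\|\cN^j\cD^{1/2}w\|+\|\cN^jS_\lambda^{1/2}w\|\lesssim_j\ell^{2j\varepsilon/\eta}\|\cN^j\cD^{-1/2}f\| .
\]
\end{lemma}

\begin{proof}
In both cases $\|S_\lambda^{1/2}w\|^2=\operatorname{Re}\langle w,f\rangle\le\|\cD^{1/2}w\|\|\cD^{-1/2}f\|$ and $\Pi\cG w=\Pi(S_\lambda w-f)$. Inserting these into~\eqref{eq:coer} proves the case $j=0$.

The function $\cN^jw$ solves the same equation with source $\cN^jf+[\cN^j,\cG]w$, projected by $\Pi$ in the second case. By~\eqref{eq:sector} and its adjoint,
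\[
\|\cD^{-1/2}[\cN^j,\cG]w\|\lesssim_j\ell^\varepsilon\|\cN^{j-\eta/2}\cD^{1/2}w\| .
\]
For $j\ge1$ and any $\delta>0$ we have $\ell^\varepsilon\cN^{j-\eta/2}\le\delta\cN^j+C_{\delta,j}\ell^{2j\varepsilon/\eta}$. The claim follows by absorption and the case $j=0$, and for $0<j<1$ by interpolation.
\end{proof}

\subsection{Correctors}

Define $w_k\in\Pi\cC$ and $d(k)$ by
\[
\Pi(\lambda-\cL)w_k=J_k,\qquad d(k)=s(k)+\langle J_k,w_k\rangle .
\]
The kernel of $w_k$ is real and has total momentum $k$. The first chaos component of $\cL w_k$ is $-\langle J_k,w_k\rangle X_k$. This proves~\eqref{eq:corr}.

For $|k|\le m$, Lemma~\ref{lem:drift}(ii) gives $\|\cD^{-1/2}J_k\|^2\lesssim|k|^2\ell_k^{1-\alpha}$. Apply Lemma~\ref{lem:res} to $w_k$, and to the equation $(\lambda-\cL)(X_k+w_k)=(\lambda+d(k))X_k$. We find
\begin{equation}\label{eq:apriori}
d(k)\lesssim|k|^2\ell_k^{1-\alpha},\qquad\lambda+d(k)\gtrsim\jb k^2\ell_k^\alpha .
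\end{equation}

The next lemma gains a power of $\ell_k$ over what Lemma~\ref{lem:res} gives directly. Its proof commutes the equation with a slowly varying weight, in the spirit of Combes--Thomas estimates. The weight is built from the smallest partial sum of the momenta, which a splitting rarely changes.

\begin{lemma}\label{lem:small}
For $|k|\le m$ and $j\ge0$ we have $\|\cN^jw_k\|\lesssim_j\ell^{C\varepsilon}\ell_k^{-1/3}(1\wedge|k|)$, with $C=C(j,\theta)$.
\end{lemma}

\begin{proof}
Let $y=\ell_k^{1/3}$. On configurations of length $n\ge2$ and total momentum $k$, define
\[
\rho(\bk)=\jb k\vee\min_{\emptyset\ne I\subsetneq\{1,\dots,n\}}\Big|\sum_{i\in I}k_i\Big|,\qquad F=1\wedge\frac1y\log\frac\rho{\jb k}.
\]

\textbf{Step 1.} We bound the commutator $[F,\cG]$. The partial sums of $\bk'$ are those of $\bk$, together with sums containing exactly one of $p$ and $q=k_i-p$. Hence $\rho(\bk')\le\rho(\bk)$.

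Let $D=n+\log\ell$, and call a splitting \emph{bad} if $\rho(\bk')<e^{-D}\rho(\bk)$. In that case $\rho(\bk)>e^D\jb k$, so $\rho(\bk)\le|k_1|\le\cE(\bk)^{1/2}$. Moreover $p$ lies in one of $2^n$ discs of radius $e^{-D}\rho(\bk)\ge1$, whose centres depend only on $\bk$ and $i$. Use~\eqref{eq:schur} with constant $\varpi$, together with $\cE(\bk')\gtrsim\cE(\bk)$. For $\varphi\in\cH_n$ and $|b|\le1$ this gives
\[
\|\cE^{-1/2}\cG_+[b1_{\rm bad}]\varphi\|^2\lesssim n^22^ne^{-2D}\|E^{1/2}\varphi\|^2\lesssim\ell^{-2}e^{-n}\|\cE^{1/2}\varphi\|^2 .
\]
For all other splittings $|F(\bk)-F(\bk')|\le D/y$, and~\eqref{eq:sector} applies. Adding the adjoint bounds for $\cG_-$ and using~\eqref{eq:Dlow}, we obtain
\[
\|\cN^j\cD^{-1/2}[F,\Pi\cG\Pi]w_k\|\lesssim_j\ell^{2\varepsilon}y^{-1}\|\cN^{j+2}\cD^{1/2}w_k\|\lesssim_j\ell^{C\varepsilon}y^{-1}|k|\,\ell_k^{1/4}.
\]
The last inequality is Lemma~\ref{lem:res}.

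\textbf{Step 2.} On the support of $(1-F)J_k$ we have $|p|,|q|\lesssim e^y\jb k$, and therefore $1+\tau\gtrsim\ell_k$. Since $\cE\gtrsim\jb k^2+|p|^2$, it follows that $\|\cD^{-1/2}(1-F)J_k\|^2\lesssim|k|^2y\,\ell_k^{-\alpha}$. Now
\[
\Pi(\lambda-\cL)(1-F)w_k=(1-F)J_k-[F,\Pi\cG\Pi]w_k ,
\]
so Lemma~\ref{lem:res} gives
\[
\|\cN^j\cD^{1/2}(1-F)w_k\|+y^{-1}\|\cN^j\cD^{1/2}w_k\|\lesssim_j\ell^{C\varepsilon}|k|\big(y^{1/2}\ell_k^{-1/4}+y^{-1}\ell_k^{1/4}\big)\simeq\ell^{C\varepsilon}|k|\,\ell_k^{-1/12}.
\]

\textbf{Step 3.} Let $x=\log_+(\cE^{1/2}/\jb k)$. On configurations of total momentum $k$ we have
\[
\cE\ge\cN^{-1}\jb k^2e^{2x},\qquad1+\tau\ge\ell_k/(1+x),\qquad yF\le x.
\]
By~\eqref{eq:Dlow}, $\cD\gtrsim\cN^{-3}\jb k^2\ell_k^\alpha(1+y^2F^2)$. Writing $w_k=(1-F)w_k+Fw_k$, we get
\[
\|\cN^jw_k\|\lesssim\jb k^{-1}\ell_k^{-\alpha/2}\big(\|\cN^{j+2}\cD^{1/2}(1-F)w_k\|+y^{-1}\|\cN^{j+2}\cD^{1/2}w_k\|\big).
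\]
Step~2 concludes the proof.
\end{proof}

We now correct a function of any chaos by correcting one of its modes at a time. Set
\[
W\varphi=\sum_kw_k\diamond a_k\varphi,\qquad\cK\varphi=\sum_kw_k\diamond\cL a_k\varphi+\sum_k\mathcal B(w_k,a_k\varphi).
\]
We have $\cL\varphi=\sum_k\cL X_k\diamond a_k\varphi+\cG_-\varphi$. Together with~\eqref{eq:leib} and~\eqref{eq:corr}, this gives the exact identity
\begin{equation}\label{eq:two}
(\lambda-\cL)(\varphi+W\varphi)=(\lambda+\dG(d))\varphi-\cG_-\varphi-\cK\varphi .
\end{equation}

\begin{lemma}\label{lem:two}
Let $\varphi\in\cH_n$ be supported on momenta with $|k|\le m$ and $\ell_k\ge L$. Then, with constants depending on $n$,
\[
\|W\varphi\|\lesssim\ell^{C\varepsilon}L^{-1/3}\|\varphi\|,\qquad\|\cD^{-1/2}\cK\varphi\|\lesssim\ell^{1/2+C\varepsilon}L^{-1/3}\|\cE^{1/2}\varphi\| .
\]
\end{lemma}

\begin{proof}
On $\cH_j\otimes\cH_i$ the Wick product is $\binom{i+j}i^{1/2}$ times the symmetrisation. For $i\le n$ this factor is polynomial in $j$. Such factors, and the factor $\cN^2$ in~\eqref{eq:Dlow}, are absorbed by Lemma~\ref{lem:small}. It therefore suffices to estimate unsymmetrised kernels, with $\cE$ in place of $\cD$.

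The $w_k$ are mutually orthogonal, which gives the bound on $W\varphi$. By Lemma~\ref{lem:drift}(ii) with $g=1$ and its adjoint,
\[
\sum_k\|\cE^{-1/2}\cL a_k\varphi\|^2\lesssim\ell\,\|\cE^{1/2}\varphi\|^2 .
\]
Adding momenta to a configuration increases $\cE$, so this bounds the first sum in $\cK\varphi$.

In the second sum, $|c(p,q)|\le|p+q|$ cancels against $\cE^{-1/2}$. The $j$-th chaos components of the $w_k$ then contribute a kernel bounded, up to a polynomial in $j$, by
\[
R^{-1}\sum_{p+q=r}|w_k(p,p_2,\dots,p_j)|\,|\varphi(k,q,k_3,\dots,k_n)|,\qquad k=p+p_2+\dots+p_j .
\]
Here the free variables are $r$, $p_2,\dots,p_j$ and $k_3,\dots,k_n$. Once they are fixed, the sum can be indexed by $k$. Apply the Cauchy--Schwarz inequality with $\int_k\jb k^{-2}1_{|k|\le m}\lesssim\ell$, and then sum over the free variables. The squared norm of the kernel is at most a constant times $\ell\sum_k\jb k^2\|1_{\cN=j}w_k\|^2\|a_k\varphi\|^2$. Lemma~\ref{lem:small} concludes the proof.
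\end{proof}

\subsection{The effective viscosity}

Applying~\eqref{eq:two} on the second chaos closes the equation for $d$.

\begin{lemma}\label{lem:mct}
Let $\beta=1/30$ and $L=\ell^{6/7}$. For $|k|\le m$, with $q=k-p$,
\[
d(k)=\int_p1_{\ell_p,\ell_q\ge L}\,\frac{2c(p,q)^2}{\lambda+d(p)+d(q)}+O\big(|k|^2\ell^{1/2-\beta}\big).
\]
\end{lemma}

\begin{proof}
Let $J^\circ$ be the restriction of $J_k$ to $\ell_p,\ell_q\ge L$, and let $\varphi=(\lambda+\dG(d))^{-1}J^\circ$. The integral in the statement is $\langle J_k,\varphi\rangle$. By~\eqref{eq:apriori}, $\lambda+\dG(d)\gtrsim(1+\tau)^\alpha\cE$ on the support of $J^\circ$. Summing over dyadic shells in $p$ gives
\[
\|\cE^{1/2}\varphi\|^2\lesssim|k|^2\ell^{2\varepsilon},\qquad\|\cD^{-1/2}(J_k-J^\circ)\|^2\lesssim|k|^2L^{1-\alpha}.
\]
Since $\Pi\cG_-\varphi=0$, identity~\eqref{eq:two} yields
\[
\Pi(\lambda-\cL)(w_k-\varphi-W\varphi)=J_k-J^\circ+\Pi\cK\varphi .
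\]
By Lemmas~\ref{lem:res} and~\ref{lem:two},
\[
\|\cD^{1/2}(w_k-\varphi-W\varphi)\|\lesssim|k|\ell^{C\varepsilon}\big(L^{1/4}+\ell^{1/2}L^{-1/3}\big)\simeq|k|\ell^{3/14+C\varepsilon}.
\]
The function $W\varphi$ has no component in $\cH_2$, and $\|\cD^{-1/2}J_k\|\lesssim|k|\ell^{1/4+\varepsilon}$. Hence $\langle J_k,w_k-\varphi\rangle=O(|k|^2\ell^{13/28+C\varepsilon})$. It remains to take $\varepsilon$ small and to note that $s(k)\lesssim|k|^2$.
\end{proof}

We have no a priori information on the continuity or isotropy of $d$. The following comparison argument needs neither.

\begin{lemma}\label{lem:ode}
Uniformly in $|k|\le\ell$, we have $H(k):=d(k)/|k|^2=(1+o(1))\sqrt{2c_0\ell}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $A_j=\{p\in\Lambda:me^{-j-1}<|p|\le me^{-j}\}$ and $j(k)=\lfloor\ell_k-3\log\ell\rfloor$. Suppose that $L\le j<j(k)$ and $p\in A_j$. Then $|p|\ge\ell^2\jb k$ and $\ell_p,\ell_q\in[j,j+3]$. By~\eqref{eq:apriori},
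\begin{equation}\label{eq:Hrough}
j^\alpha\lesssim H(p),H(q)\lesssim j^{1-\alpha}.
\end{equation}
All other $p$ contribute $O(|k|^2\log\ell)$ to the integral in Lemma~\ref{lem:mct}, because the denominator is $\gtrsim\jb k^2+|p|^2$. We also have $\int_p1_{A_j}|p|^{-2}\sin^2\phi\cos^2\phi=c_0+O(\ell^{-2})$. Using~\eqref{eq:c}, we obtain
\begin{equation}\label{eq:H}
H(k)=c_0\sum_{L\le j<j(k)}I_j(k)+O(\ell^{1/2-\beta}).
\end{equation}
Here $I_j(k)$ is the mean of $2/(H(p)+H(k-p))$ under the probability on $A_j$ proportional to $|p|^{-2}\sin^2\phi\cos^2\phi$. There is an absolute constant $c_1\in(0,1)$ such that this probability gives mass at least $c_1$ to any set containing half of the points of $A_j$.

Let $j_1=\lceil\ell^{1-\beta}\rceil$ and $\varepsilon<\beta/2$, so that $\ell^{1/2-\beta}=o(j_1^\alpha)$. By~\eqref{eq:Hrough} and~\eqref{eq:H}, there are numbers $H_{j_1}^-\simeq j_1^\alpha$ and $H_{j_1}^+\simeq j_1^{1-\alpha}$ such that
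\begin{equation}\label{eq:start}
2H^-_{j_1}\le H(k)-c_0\sum_{j_1\le j<j(k)}I_j(k)\le H^+_{j_1}\qquad\text{whenever }\ell_k\ge j_1 .
\end{equation}

\textbf{Step 2.} For $j_1\le j<\max_kj(k)$ we define barriers recursively. Put
\[
Q_j=H_j^+H_j^-,\qquad x_j=\log(H_j^+/H_j^-),\qquad\kappa_j=c_1\tanh(x_j/4).
\]
Let $(b_j^+,b_j^-)=(1-\kappa_j,1)$ if $H\ge Q_j^{1/2}$ on at least half of $A_j$, and $(b_j^+,b_j^-)=(1,1+\kappa_j)$ otherwise. Set
\[
H_{j+1}^+=H_j^++c_0b_j^+/H_j^-,\qquad H_{j+1}^-=H_j^-+c_0b_j^-/H_j^+ .
\]
Since $Q_j\ge Q_{j_1}\simeq j_1$ is large, $x_j$ stays non-negative and
\begin{equation}\label{eq:rec}
x_j-x_{j+1}\ge\frac{c_0\kappa_j}{2Q_j},\qquad Q_{j+1}-Q_j=2c_0+O(\kappa_j+Q_j^{-1}),\qquad 0\le Q_{j+1}-Q_j\le1 .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
b_j^-/H_j^+\le I_j(k)\le b_j^+/H_j^-\qquad\text{whenever }j_1\le j<j(k).
\end{equation}
Assume this for all indices smaller than $j$, and let $p\in A_j$ and $q=k-p$. Then $j(p)$ and $j(q)$ lie between $j-O(\log\ell)$ and $j$. So~\eqref{eq:start} and the induction hypothesis give $H(p),H(q)\in[H_j^-,H_j^+]$. The $O(\log\ell)$ increments missing from the lower bound are covered by the factor $2$ in~\eqref{eq:start}.

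It follows that $1/H_j^+\le2/(H(p)+H(q))\le1/H_j^-$. Where $H(p)\ge Q_j^{1/2}$, the upper bound improves by the factor $1-\tanh(x_j/4)$. Where $H(p)\le Q_j^{1/2}$, the lower bound improves by the factor $1+\tanh(x_j/4)$. Averaging proves~\eqref{eq:claim}. In particular, $H^-_{j(k)}\le H(k)\le H^+_{j(k)}$ for $|k|\le\ell$.

\textbf{Step 3.} Fix $\delta>0$ and let $j_2=\lceil\ell^{1-\beta/2}\rceil$. We have
\[
x_{j_1}\le2\varepsilon\log\ell+O(1),\qquad\sum_{j_1\le j<j_2}Q_j^{-1}\ge\frac\beta2\log\ell-O(1).
\]
Choose $\varepsilon<c_0c_1\beta\tanh(\delta/4)/8$. Then~\eqref{eq:rec} forces $x_{j_2}\le\delta$ for large $m$, and so $x_j\le\delta$ for all $j\ge j_2$. For $|k|\le\ell$ we have $j(k)=\ell-O(\log\ell)$. Since $Q_{j_2}=o(\ell)$, \eqref{eq:rec} gives $Q_{j(k)}=2c_0\ell(1+O(\delta))$, with an absolute implicit constant. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
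We have already proved~\eqref{eq:corr}. Since $\sqrt{2c_0}=\nu_*$, the bounds~\eqref{eq:key} are Lemmas~\ref{lem:small} and~\ref{lem:ode}.

Let $\varphi\in\cH_{n,K}$ have norm one, with $n\ge1$. Then $\|\cG_-\varphi\|\lesssim_{n,K}1$, and Lemma~\ref{lem:two} applies with $L=\ell/2$. By Lemma~\ref{lem:res}, $\|(\lambda-\cL)^{-1}f\|\lesssim\lambda^{-1/2}\|\cD^{-1/2}f\|$ for centred $f$. So~\eqref{eq:two} gives
\[
\|(\lambda-\cL)^{-1}(\lambda+\dG(d))\varphi-\varphi\|\lesssim_{n,K}\ell^{-1/3+C\varepsilon}+\ell^{-1/4}\ell^{1/6+C\varepsilon}=o(1).
\]
Finally, $\lambda^{-1}\dG(d)\varphi=\nu_*E\varphi+o(1)$ and $\lambda(\lambda-\cL)^{-1}$ is a contraction. This proves~\eqref{eq:resconv}.
\end{proof}

\section{Bounds on the drift}\label{s:drift}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
(i) For $\psi\in\cH_{n+1}$,
\[
\langle\psi,\Gamma^{1/2}\cG_+[b]\varphi\rangle=n\sqrt{n+1}\,R^{-1}\sum\overline{\psi(\bk')}\,\Gamma(\bk')^{1/2}\,b\,c(p,q)\,\varphi(\bk),
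\]
where the sum runs over $\bk'=(p,q,k_2,\dots,k_n)$. Apply the Cauchy--Schwarz inequality with weight $\varpi$. By symmetry, $n(n+1)\sum1_{b\ne0}|\psi|^2\varpi\le\|\psi\|^2$. By symmetry and~\eqref{eq:c}, the other factor is at most the right-hand side of~\eqref{eq:schur}.

(ii) We separate high and low splittings, a device also used in~\cite{GP,CMT}. Call a splitting \emph{high} if $|p|^2,|q|^2>\cE(\bk)$.

For the other splittings, $|p|^2,|q|^2\lesssim\cE(\bk)$. Use (i) with $\varpi\simeq(|p|^2+|q|^2+\cE(\bk')/n)/(n\cE(\bk'))$. Since
\[
\int_p\frac{1_{|p|^2\lesssim\cE(\bk)}}{|p|^2+\cE(\bk)/n}\lesssim\log(en),
\]
their contribution is within the claimed error.

After a high splitting, $p$ and $q$ are strictly larger in modulus than all other momenta of $\bk'$. So at most one unordered pair contributes to the symmetrisation, and the squared norm of the high part is exactly
\[
\sum_\bk|\varphi(\bk)|^2\sum_i\int_p1_{\rm high}\,\frac{2b^2c(p,q)^2g(\tau(\bk'))}{\cE(\bk')} .
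\]
It suffices to evaluate the integral for $b=1$. Let $r=\cE(\bk)^{1/2}\ge1\vee|k_i|$. The regions $|p|\le100r$ and $|p|\ge m/100$ contribute $O(g(0)|k_i|^2)$. For the second region we use $M=m$ if $\theta=1$, and $\cE(\bk')\ge m^{2-2\theta}|p|^{2\theta}$ if $\theta>1$. In between, by~\eqref{eq:c},
\[
\frac{2c(p,q)^2}{\cE(\bk')}=\frac{|k_i|^2}{|p|^2}\Big(\sin^2\phi\cos^2\phi+O\Big(\frac r{|p|}\Big)\Big),\qquad\tau(\bk')=\log\frac m{|p|}+O(1).
\]
Passing from the sum to an integral produces errors of the same two forms. As $g$ is monotone, a bounded shift of its argument changes its integral by $O(g(0))$. Since $(2\pi)^{-2}\int_0^{2\pi}\sin^2\phi\cos^2\phi\,\dd\phi=c_0$, the integral equals $|k_i|^2\big(G(\tau(\bk))+O(g(0))\big)$.
\end{proof}

\section{The hyperviscous case}\label{s:hyper}

In this section $\theta>1$. The bare dissipation of a mode of order one is then polynomially small in $m$. We recover an ordinary viscosity from the splittings into a shell of high momenta, whose radius depends on the order of the chaos.

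\begin{proof}[Proof of Lemma~\ref{lem:hypo}]
Since $\cE\lesssim S_\lambda+E$, it suffices to bound $\|\cN^{-\gamma/2}E^{1/2}w\|$.

\textbf{Step 1.} Fix a dyadic integer $n$ and a large constant $C_1$. Let
\[
\kappa=n^{-\gamma},\quad r=m\,n^{(\theta-1)/(4\theta^2)},\quad\bar r=C_1m\,n^{(\theta+1)/(4\theta^2)},\quad\sigma=s(r),\quad\bar\sigma=s(\bar r).
\]
The exponents are chosen so that
\begin{equation}\label{eq:exps}
\bar\sigma\simeq\bar r^2/\kappa,\qquad nr^2\bar r^2\simeq\bar\sigma^2,\qquad\kappa|k|^2\lesssim s(k)+\sigma/n\quad\text{for all }k .
\end{equation}
Write $\|\cdot\|_n$ for the norm restricted to the chaoses of order between $n/2-3$ and $4n+3$. On these chaoses $\kappa E\lesssim S+\sigma$, and so $m^2+S+\cN^{-\gamma}\cE\lesssim\bar\sigma+S$. Put
\[
Q=S+\kappa E,\qquad B_n=\|S^{1/2}w\|_n+\|(\bar\sigma+S)^{-1/2}\Pi\cG w\|_n .
\]
We will show that
\begin{equation}\label{eq:goal}
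\kappa\|1_{n\le\cN\le2n}E^{1/2}w\|^2\lesssim B_n\big(B_n+\|Q^{1/2}w\|_n\big).
\end{equation}
The lemma follows by summing over $n$ and using Young's inequality.

If $2\bar r>M$, admissibility gives $\kappa\lesssim(Rm)^{2-2\theta}\lesssim s(k)/|k|^2$ on $\Lambda$, and~\eqref{eq:goal} is trivial. So assume $2\bar r\le M$. The part of~\eqref{eq:goal} where $S\ge\sigma/2$ is also trivial, since there $\kappa E\lesssim S$.

Choose Lipschitz functions $\chi_1,\chi_2$ with $1_{[0,1/2]}\le\chi_1\le1_{[0,1]}$ and $1_{[1,2]}\le\chi_2\le1_{[1/2,4]}$. Set $\chi=\chi_1(S/\sigma)\chi_2(\cN/n)$ and $v=\chi w$. All momenta of $v$ have modulus at most $r$.

For $|k|\le r$, let $\psi_k$ be the restriction of $\bar\sigma^{-1}J_k$ to $\bar r\le|p|,|q|\le2\bar r$, and let $\cT=\sum_{|k|\le r}\psi_k\diamond a_k$. By~\eqref{eq:c}, if $C_1$ is large,
\[
d_0(k):=\langle J_k,\psi_k\rangle=\bar\sigma\|\psi_k\|^2\simeq\kappa|k|^2 .
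\]
The $\psi_k$ are orthogonal, and the Wick product is isometric on factors with disjoint sets of momenta. Hence
\[
\|(\bar\sigma+S)^{1/2}\cT v\|^2\simeq V^2,\qquad V^2:=\bar\sigma\sum_k\|\psi_k\|^2\|a_kv\|^2\lesssim\|Q^{1/2}w\|_n^2 .
\]
Since $\cG_-\psi_k=-d_0(k)X_k$, formula~\eqref{eq:leib} gives
\begin{equation}\label{eq:GT}
\cG\cT v=-\dG(d_0)v+Y_1+Y_2+Y_3+\cT\cG v,
\end{equation}
where
\[
Y_1=\sum_k\cG_+\psi_k\diamond a_kv,\qquad Y_2=\sum_k\mathcal B(\psi_k,a_kv),\qquad Y_3=\sum_k\psi_k\diamond[\cG,a_k]v.
\]
The last four terms of~\eqref{eq:GT} always contain a momentum of modulus at least $\bar r$, so $S\ge\bar\sigma$ on their supports. Pairing with $w$ yields
\[
\langle w,\dG(d_0)\chi w\rangle=\langle\Pi\cG w,\cT v\rangle+\langle w,Y_1+Y_2+Y_3+\cT\cG v\rangle .
\]
Therefore~\eqref{eq:goal} follows once we prove
\begin{equation}\label{eq:todo}
\|S^{-1/2}Y_i\|\lesssim V,\qquad\|S^{-1/2}\cT\cG v\|\lesssim B_n+\|Q^{1/2}w\|_n .
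\end{equation}

\textbf{Step 2.} We bound the $Y_i$. We use that $\|\sum_ja_j^*\Phi_j\|^2\lesssim n\sum_j\|\Phi_j\|^2$ on chaoses of order $O(n)$.

At most one of the three momenta of $\cG_+\psi_k$ has modulus $\le r$. For the part with none, the Wick product in $Y_1$ is isometric and the terms are orthogonal in $k$. By~\eqref{eq:schur},
\[
\|S^{-1/2}\cG_+\psi_k\|^2\lesssim\bar r^2\int_p\frac{\|\psi_k\|^2}{\bar\sigma+s(p)}\lesssim\frac{\bar r^4}{\bar\sigma}\|\psi_k\|^2\lesssim\bar\sigma\|\psi_k\|^2 .
\]
The part with exactly one has squared norm $\lesssim\bar r^2r^2\|\psi_k\|^2$, and the creation of its low momentum costs a factor $n$. By~\eqref{eq:exps}, it contributes $O(\bar\sigma V^2)$ to $\|Y_1\|^2$.

In $Y_2$, a momentum $j$ of $a_kv$ merges with a momentum of $\psi_k$, with coefficient $O(\bar r)$. The Cauchy--Schwarz inequality in $j$, $|j|\le r$, gives
\[
\|Y_2\|^2\lesssim\bar r^2r^2\sum_{k,j}\|\psi_k\|^2\|a_ja_kv\|^2\lesssim\bar\sigma V^2 .
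\]

For $Y_3$, note that
\[
[a_k,\cG]=2R^{-1}\sum_qc(k,q)a_q^*a_{k+q}-R^{-1}\sum_{p+q=k}c(p,q)a_pa_q .
\]
This implies $\|[\cG,a_k]v\|^2\lesssim nR^{-2}\|E^{1/2}v\|^2+|k|^2r^2\sum_{p+q=k}\|a_pa_qv\|^2$. All momenta of $[\cG,a_k]v$ have modulus at most $2r$, so
\[
\|Y_3\|^2\lesssim\frac\kappa{\bar\sigma}\sum_{|k|\le r}|k|^2\|[\cG,a_k]v\|^2\lesssim\frac\kappa{\bar\sigma}\,nr^4\|E^{1/2}v\|^2\lesssim\bar\sigma V^2 .
\]
This proves the first bound in~\eqref{eq:todo}.

\textbf{Step 3.} Configurations in the support of $\cG v$ have at most two momenta of modulus larger than $2r$. They also satisfy $\kappa\sum_{|k_i|\le r}|k_i|^2\lesssim\sigma$. On such functions the Wick product with a pair from the shell is bounded, and therefore
\begin{equation}\label{eq:TG}
\|S^{-1/2}\cT\cG v\|^2\lesssim\frac\kappa{\bar\sigma}\sum_{|k|\le r}|k|^2\|a_k(\bar\sigma+S)^{-1/2}\cG v\|^2\lesssim\frac\sigma{\bar\sigma}\|(\bar\sigma+S)^{-1/2}\cG v\|^2 .
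\end{equation}
Write
\[
\cG v=\chi\Pi\cG w+\cG_+[b_1]w-\cG_+[b_2]^*w,
\]
with $b_1=\chi(\bk)-\chi(\bk')$ and $b_2=\chi(\bk')-(\Pi\chi)(\bk)$. The first term contributes $O(B_n^2)$ to~\eqref{eq:TG}.

Let $b\in\{b_1,b_2\}$ and $\omega(p)=n^{-1}+1\wedge(s(p)/\sigma)$. Where $b\ne0$, the configuration $\bk$ has length $\simeq n$ and $Q(\bk)\lesssim\sigma$. In particular $|k_i|\lesssim r$ and $\sum_i\omega(k_i')\lesssim1$. Also $|b|\lesssim\omega(p)+\omega(q)$. (The projection $\Pi$ matters only for $n\le2$, when this bound is trivial.) Thus we may use~\eqref{eq:schur} with $\varpi\simeq\omega(p)\omega(q)$, and
\[
\frac{b^2}\varpi\lesssim\frac{\omega(p)}{\omega(q)}+\frac{\omega(q)}{\omega(p)}\lesssim1+\frac{n\,s(k_i)}\sigma1_{|p|\le3|k_i|}.
\]
We have $Q(\bk')\gtrsim Q(\bk)+s(p)$ and $\int_p(Q(\bk)+s(p))^{-1}\lesssim r^2/Q(\bk)$. With~\eqref{eq:exps} we obtain
\begin{align*}
\|(\bar\sigma+S)^{-1/2}\cG_+[b]\varphi\|^2&\lesssim\Big\langle\varphi,\Big(\frac{\bar r^2}{\bar\sigma}E+\frac{nr^4}{\sigma\bar\sigma}S\Big)\varphi\Big\rangle\lesssim\frac{\bar\sigma}\sigma\|Q^{1/2}\varphi\|^2,\\
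\|Q^{-1/2}\cG_+[b]\varphi\|^2&\lesssim\Big(\frac{r^2}\kappa+\frac{nr^4}\sigma\Big)\|\varphi\|^2\lesssim\frac{\bar\sigma^2}\sigma\|\varphi\|^2 .
\end{align*}
Use the first bound for $b_1$ and the adjoint of the second for $b_2$. Both terms contribute $O(\|Q^{1/2}w\|_n^2)$ to~\eqref{eq:TG}, which completes the proof of~\eqref{eq:todo}.
\end{proof}

\begin{proof}[End of the proof of Lemma~\ref{lem:incr}]
Take $n=1$ in the construction above, so that $r=m$ and $\bar\sigma\simeq m^2$. Let $\psi=\cT\dG(d_0)^{-1}J'$ and $V=\|E^{-1/2}J'\|$. Then $\psi\in\cH_3$ has momenta $O(m)$, and $m\|\psi\|+\|S^{1/2}\psi\|\lesssim V$.

By~\eqref{eq:GT}, $\cG\psi=-J'+Y$, where $Y$ is the part of $\cG\psi$ having a momentum of modulus at least $\bar r$. By~\eqref{eq:schur} and its adjoint, $\|S^{-1/2}Y\|\lesssim m\|\psi\|\lesssim V$. Since $J'=-\cL\psi+Y-S\psi$, \eqref{eq:ito} and hypercontractivity give
\[
\Big\|\int_0^tJ'(u_{t'})\,\dd t'\Big\|_{L^p}\lesssim_p(t^{1/2}+m^{-1})V .
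\]
The left-hand side is also $\lesssim_pt\|J'\|\lesssim tmV$. Using the first bound for $t\ge m^{-2}$ and the second otherwise, it is $\lesssim_pt^{1/2}V$. We conclude by~\eqref{eq:Jprime}.
\end{proof}

\appendix
\section{An auxiliary result}\label{s:app}

\begin{lemma}\label{lem:dom}
The operator $\lambda-\cL$ is a bijection of $\cC$, and $\Pi(\lambda-\cL)$ is a bijection of $\Pi\cC$. For $\psi\in\cC$, the process $\mathsf M^\psi$ is a martingale with a continuous version, and $\mathbb E|\mathsf M_t^\psi|^2=2t\|S^{1/2}\psi\|^2$. In particular $\partial_tT_t\psi=T_t\cL\psi$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $m,M,R$. Since $\Lambda$ is finite, $S\simeq\cN$ and $\|\cG_\pm\varphi\|\lesssim\|\cN^{3/2}\varphi\|$. By dissipativity, both operators are injective. For the same reason, their compressions to the finite dimensional space $\{\cN\le n\}$ are invertible, with $\lambda\|w\|\le\|f\|$ for the solution $w$ with source $f$. Testing the equation against $\cN^{2j}w$ gives
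\[
\|\cN^{j+1/2}w\|^2\lesssim_j\|\cN^jf\|\|\cN^jw\|+\|\cN^{j+1/4}w\|^2 .
\]
By interpolation, all the norms $\|\cN^jw\|$ are bounded uniformly in $n$. Any limit point as $n\to\infty$ is a solution in $\cC$.

For polynomials $\psi$, the assertions on $\mathsf M^\psi$ follow from It\^o's formula. They extend to $\cC$ by truncating the chaos expansion and using stationarity and Doob's inequality.
\end{proof}

\end{document}
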